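\documentclass[aps,prd,showkeys,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\ep}{\epsilon}
\newcommand{\Si}{\Sigma}
\newcommand{\RR}{\mathbb R}
\newcommand{\du}{\dot u}
\newcommand{\tr}{\operatorname{tr}}
\allowdisplaybreaks

\begin{document}

\title{Global solutions and stable big bang formation in relativistic viscous fluid dynamics with gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Einstein's equations with a positive cosmological constant coupled to the causal conformal viscous fluid of Bemfica, Disconzi, and Noronha, whose existence theorem is local in time. For an explicit range of hydrodynamic frames, and on every closed orientable three-manifold, we find an open set of smooth initial data whose maximal development can be described completely. No symmetry is assumed. To the future the spacetime is geodesically complete and approaches de Sitter space. To the past it ends in a big bang at which the curvature blows up without oscillations, although no scalar field or stiff fluid is present. The oscillations are suppressed by viscosity, which changes the Kasner relations to $\sum p_i=1-2m$ and $\sum p_i^2=1-4m^2$, where $m=\eta/(\chi+2\eta)$. These spacetimes are $C^2$-inextendible and violate the weak energy condition near the singularity. On the torus, such data occur arbitrarily close to those of the radiation-filled Friedmann universe.
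\end{abstract}

\keywords{Relativistic viscous fluid dynamics, global existence, nonlinear stability, big bang singularities, conformal fluids.}

\maketitle

\section{Introduction\label{s:intro}}

A theory of viscous fluids that is to be used in general relativity must have a causal initial value problem when coupled to Einstein's equations. Bemfica, Disconzi, and Noronha \cite{BDN} showed that a conformal fluid with only first-order viscous corrections has this property if its hydrodynamic frame is suitably chosen. They proved causality and local existence for Gevrey data, together with linear stability on a fixed Minkowski background. They left open the long-time dynamics, and in particular whether the energy density stays positive and the weak energy condition persists.

Their model and its extensions \cite{Kovtun,BDN22} are now called BDNK theory, and its local theory is well developed. Well-posedness in Sobolev spaces was proved for the conformal fluid on a flat background in \cite{BDRS}, and for general fluids coupled to gravity in \cite{BDN22}. Further hyperbolic formulations were given in \cite{SA,Patel,Sorensen}. The global results in the literature concern a fixed flat metric. Sroczinski \cite{Sro} proved global existence and decay near constant states, and Sroczinski and Zumbrun \cite{SZ} proved stability of small shock profiles. With dynamical gravity, isotropic cosmologies were studied in \cite{BDNS}. We know of no published result that describes the maximal development of the Einstein--BDNK system for an open set of data.

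This paper proves such a result for the original system of \cite{BDN}, in both time directions. The solutions expand forever to the future, as perfect radiation fluids do when $\Lambda>0$ \cite{Friedrich86,LVK}. To the past they have a stable singularity of a kind that the perfect fluid is not expected to have.

\subsection{About big bang singularities}

Near a spacelike singularity one expects the geometry along each worldline to resemble $-dt^2+\sum t^{2p_i}(dx^i)^2$. Spatial curvature remains negligible only if
\begin{equation}
p_i+p_j-p_k<1\qquad\text{for distinct } i,j,k. \label{sub}
\end{equation}
In vacuum $\sum p_i=\sum p_i^2=1$, and \eqref{sub} cannot hold. The same relations are expected for a perfect radiation fluid. This is the origin of the oscillations predicted by Belinskii, Khalatnikov, and Lifshitz \cite{BKL} and proved for Bianchi IX models in \cite{RingIX}.

A scalar field or a stiff fluid relaxes the second relation, so that \eqref{sub} becomes possible. Stability of the resulting quiescent singularities was proved by Rodnianski and Speck \cite{RS} near isotropic solutions, and for scalar fields by Fournodavlos, Rodnianski, and Speck \cite{FRS} in the whole range \eqref{sub}. Later work removed the need for a background solution \cite{OPR}, localized the results \cite{BO,FG}, and treated both time directions \cite{FU}. In four dimensions and without symmetry, all of these theorems rely on a scalar field or a stiff fluid.

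That viscosity can alter a singularity is an old idea. It was explored for homogeneous Navier--Stokes cosmologies in \cite{BK}, for Kasner-type metrics with a prescribed viscosity in \cite{BP}, and for the Friedmann singularity in Israel--Stewart theory in \cite{Belinski}. In the theory of \cite{BDN} the viscosity $\eta$ obeys a second-order equation. We find that this equation drives $\eta t$ to a universal constant, so that the viscous stress enters Einstein's equations at leading order. Both Kasner relations change, and \eqref{sub} then holds on an open set of exponents.

\subsection{Organization of the paper}

Section \ref{s:model} recalls the model and section \ref{s:results} states the theorems. Section \ref{s:hyp} puts the equations in symmetric hyperbolic form. Section \ref{s:hom} treats homogeneous solutions and the linear stability of their end states. The theorems are proved in section \ref{s:nonlinear}. Applications, limitations, and conclusions occupy sections \ref{s:appl}--\ref{s:concl}.

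\subsection{Conventions}

We set $c=8\pi G=1$ and use the signature $(-+++)$. Greek indices take the values $0,\dots,3$ and Latin indices the values $1,2,3$. Repeated indices are summed, and brackets denote antisymmetrization with weight $1/2$. Throughout, $\Si$ is a closed, connected, orientable three-manifold. Such a manifold is parallelizable. We fix an analytic structure on it and an analytic frame $X_I$, $I=1,2,3$, using the density of analytic tensor fields among smooth ones \cite{Grauert}.

\section{Conformal viscous hydrodynamics\label{s:model}}

Let $u$ be the unit flow velocity, $\du=\nabla_uu$ its acceleration, $\theta$ its expansion, $\sigma$ its shear, and $\Delta=g+u\otimes u$. In a conformal fluid the shear viscosity is proportional to the cube of the temperature. We therefore use $\eta>0$ as the thermodynamic variable and write $\ep=c_0\eta^{4/3}$, with $c_0>0$ constant. The other transport coefficients are $\chi=a_1\eta$ and $\lambda=a_2\eta$. With $\phi=\log\eta$, the energy-momentum tensor of \cite{BDN} is
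\begin{equation}
T^{\mu\nu}=\rho\Big(u^\mu u^\nu+\frac13\Delta^{\mu\nu}\Big)-2\eta\sigma^{\mu\nu}+a_2\eta\,(q^\mu u^\nu+q^\nu u^\mu), \label{T}
\end{equation}
where
\[
\rho=\ep+a_1\eta\alpha,\qquad \alpha=u(\phi)+\theta,\qquad q_\mu=\du_\mu+\tfrac13\Delta_\mu^\nu\nabla_\nu\phi .
\]
Since $T$ is traceless, Einstein's equations read
\begin{equation}
R_{\mu\nu}=T_{\mu\nu}+\Lambda g_{\mu\nu},\qquad \Lambda=3H^2,\quad H\ge0 . \label{EE}
\end{equation}
We always assume
\begin{equation}
a_1>4,\qquad a_2\ge\frac{3a_1}{a_1-1}. \label{frame}
\end{equation}
These are the conditions of \cite{BDN} without the endpoint $a_1=4$. The squares of the two longitudinal characteristic speeds are the roots of
\[
\Pi(x)=x^2-\Big(\frac23+\frac4{3a_2}\Big)x+\frac{a_1-4}{9a_1}.
\]
We have $\Pi(0)>0$, $\Pi(1/3)<0$, and $\Pi(1)=\frac49(1-\frac1{a_1}-\frac3{a_2})\ge0$. Hence both roots lie in $(0,1]$.

Initial data consist of a metric $h$ on $\Si$, a second fundamental form $\kappa$, the value $\eta_0>0$ of $\eta$, the tangential part $v$ of $u$, and the normal derivatives of $\eta$ and $u$. They must satisfy the constraints
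\begin{equation}
T(n,n)=\tfrac12\big(R_h+(\tr\kappa)^2-|\kappa|^2\big)-\Lambda,\qquad T(n,\cdot)|_{T\Si}=\operatorname{div}\kappa-d\tr\kappa . \label{con}
\end{equation}
Here $n$ is the future unit normal, and $\tr\kappa>0$ means expansion. For this fluid the constraints are solved by linear algebra. (The same inversion recovers the primitive variables in numerical work \cite{PMP}.)

\begin{lemma}\label{l:con}
For any $(h,\kappa,\eta_0,v)$, equations \eqref{con} determine the normal derivatives of $\eta$ and $u$ uniquely. They are analytic functions of $h,\kappa,\eta_0,v$ and their derivatives of order at most two.
\end{lemma}

\begin{proof}
The covector $T(n,\cdot)$ is an affine function of $n(\phi)$ and of $b=\nabla_nu\perp u$. Let $(\xi_0,\xi)$ be the components of $-g(n,\cdot)$ in the rest frame of the fluid, so that $\xi_0>|\xi|$. Up to signs and a factor $\eta$, the linear part is
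\[
\big(a_1\xi_0\alpha+a_2\,\xi\cdot q,\ \ a_2\xi_0q+\tfrac13a_1\alpha\xi-2\sigma\xi\big).
\]
In this expression $\alpha=\xi_0n(\phi)+\xi\cdot b$, $q=\xi_0b+\frac13n(\phi)\xi$, and $\sigma$ is the symmetric traceless part of $\xi\otimes b$. Splitting $b$ along and across $\xi$, we find the determinant $a_1a_2(a_2\xi_0^2-|\xi|^2)^2|\xi|^4\,\Pi(\xi_0^2/|\xi|^2)$. This polynomial does not vanish for $\xi_0>|\xi|$.
\end{proof}

From now on an \emph{initial data set} is an arbitrary smooth quadruple $(h,\kappa,\eta_0,v)$ with $h$ Riemannian and $\eta_0>0$. We give the set of data the $C^\infty$ topology.

\section{Global existence and big bang formation\label{s:results}}

Set $m=1/(a_1+2)$, so that $0<m<1/6$. Let $\mathcal P$ be the set of symmetric $3\times3$ matrices whose eigenvalues satisfy the \emph{viscous Kasner relations}
\begin{equation}
p_1+p_2+p_3=1-2m,\qquad p_1^2+p_2^2+p_3^2=1-4m^2, \label{kasner}
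\end{equation}
and, for each $i$, the inequalities
\begin{equation}
p_i>-m,\qquad \mu_i:=\frac13-p_i+\frac{2}{a_2}(1-2m+p_i)>0 . \label{stab}
\end{equation}
The first inequality is equivalent to \eqref{sub}. The second governs the velocity of the fluid. For a symmetric traceless $\sigma\neq0$, the matrix
\[
p(\sigma)=\frac{1-2m}3\,\mathrm{Id}+\sqrt{\tfrac23(1-2m)(1+4m)}\ \frac{\sigma}{|\sigma|}
\]
satisfies \eqref{kasner}. We call $\sigma$ \emph{admissible} if $p(\sigma)\in\mathcal P$. This is an open condition on the direction of $\sigma$.

\begin{theorem}\label{t:main}
Assume \eqref{frame} and $\Lambda>0$. Let $h$ be any Riemannian metric on $\Si$, let $\kappa$ be a symmetric two-tensor with trace $\theta_0$ and traceless part $\sigma_0$, and let $\eta_0>0$. Suppose that at every point
\begin{equation}
\theta_0>0,\qquad 0\le\tfrac13\theta_0^2-\tfrac12|\sigma_0|^2-\Lambda\le c_0\eta_0^{4/3},\qquad \sigma_0\text{ is admissible}. \label{hyp}
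\end{equation}
Then, for every sufficiently large constant $L$, the data $(L^2h,L^2\kappa,\eta_0,0)$ have a neighborhood in which every initial data set has a maximal globally hyperbolic development $(M,g,\eta,u)$ with the following properties.

(A) $M$ is diffeomorphic to $\RR\times\Si$, the solution is smooth, and $\ep>0$ everywhere. The spacetime is inextendible as a $C^2$ Lorentzian manifold.

(B) Every causal geodesic is future complete. Along the flow lines, $\ep$ tends to zero and the curvature tensor tends to that of de Sitter space, exponentially in proper time and uniformly on $\Si$.

(C) Every causal geodesic is past incomplete, and every flow line has finite length to the past. Let $t$ be the proper time along a flow line, measured from its past end, and let $K_{ij}=g(\nabla_{e_i}u,e_j)$ in a Fermi--Walker transported frame. There are $\gamma>0$ and a continuous map $p_\infty:\Si\to\mathcal P$ such that, uniformly as $t\to0$ and with errors $O(t^\gamma)$,
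\begin{equation}
tK\to p_\infty,\qquad t\eta\to m,\qquad t^2\,T(u,u)\to-2m(1-2m),\qquad t^4R_{\mu\nu}R^{\mu\nu}\to8m^2(1-2m). \label{asym}
\end{equation}
\end{theorem}

The scaling by $L$ makes spatial gradients small. The data need not be close to any homogeneous solution, since $\theta_0$, $\sigma_0$, and $\eta_0$ may vary by large amounts over $\Si$. The middle condition in \eqref{hyp} says that $0\le\rho\le\ep$ initially, up to terms of order $L^{-2}$. It includes the case $\rho=\ep$, in which the viscous correction to the energy density vanishes.

\begin{theorem}\label{t:torus}
Assume \eqref{frame} and $\Lambda>0$. Let $\Si=\mathbb T^3$, and let $h$, $\kappa$, and $\eta_0$ be translation invariant and satisfy \eqref{hyp}. Then (A), (B), and (C) hold for all data in a neighborhood of $(h,\kappa,\eta_0,0)$.
\end{theorem}

The hypotheses can be met on every $\Si$ whenever
\begin{equation}
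a_1>4,\qquad \frac{3a_1}{a_1-1}\le a_2\le5 . \label{window}
\end{equation}
Indeed, $p_i<1$ by \eqref{kasner}, and $\mu_i$ decreases with $p_i$, so $\mu_i>-\frac23+4(1-m)/a_2>0$. For $\sigma=\mathrm{diag}(2,-1,-1)$, the smallest eigenvalue of $p(\sigma)$ is $\frac m3\big(a_1-\sqrt{a_1^2+6a_1}\big)$, which exceeds $-m$. Thus \eqref{hyp} holds if $\sigma_0$ is a positive multiple of this matrix in a global orthonormal frame and $\theta_0$ is chosen accordingly. The range \eqref{window} contains, for every $a_1>4$, the frame whose largest characteristic speed is that of light. An example is the frame $(a_1,a_2)=(25/4,25/7)$ used in \cite{PP}.

The proof treats the two time directions separately. It shows that (C) also holds for $\Lambda=0$, and that (B) holds for every frame \eqref{frame} without the admissibility condition.

The strategy is as follows. We use the temperature as a clock, much as \cite{BO} uses a scalar field. In scale-invariant variables, in the spirit of \cite{Uggla}, the equations become a system of ordinary differential equations (ODEs) at each point, perturbed by spatial derivatives with decaying coefficients. We show that both ends of the evolution are attractors of the ODEs. Spatial derivatives are controlled by an idea from \cite{FRS}: high norms may grow at a rate that does not depend on the number of derivatives, and interpolation makes this growth harmless. For that step we need a symmetric hyperbolic formulation, which we construct first.

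\section{Symmetric hyperbolic formulation and causality\label{s:hyp}}

\subsection{Equations in a comoving frame}

As in Friedrich's treatment of perfect fluids \cite{Friedrich98}, let $e_0=u$ and let the orthonormal vectors $e_i\perp u$ be Fermi--Walker transported along $u$. Then
\[
\nabla_{0}e_0=\du_ie_i,\quad \nabla_0e_i=\du_ie_0,\quad \nabla_ie_0=K_{ij}e_j,\quad \nabla_ie_j=K_{ij}e_0+\Gamma_{ijk}e_k,
\]
with $\Gamma_{ijk}=-\Gamma_{ikj}$. In particular,
\begin{equation}
[e_0,e_i]=\du_ie_0-K_{ij}e_j. \label{comm}
\end{equation}
We write $K_{ij}=\sigma_{ij}+\omega_{ij}+\frac13\theta\delta_{ij}$ with $\omega_{ij}=K_{[ij]}$, and we set
\[
w=e_0\phi=\alpha-\theta,\qquad z_i=e_i\phi,\qquad b_i=\Gamma_{jij},\qquad \vartheta=\ep/\eta=c_0\eta^{1/3}.
\]
Then $\du=q-z/3$ and $\rho=\eta(\vartheta+a_1\alpha)$. The main unknown is
\[
V=(K_{ij},\Gamma_{ijk},\alpha,q_i,z_i)\in\RR^{25}.
\]
Let $D_iv_j=e_iv_j-\Gamma_{ijk}v_k$, extended to tensors in the usual way. The components $R_{\mu\nu\beta\gamma}=g(R(e_\mu,e_\nu)e_\beta,e_\gamma)$ are
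\begin{equation}
\begin{split}
R_{0i0j}&=e_0K_{ij}+K_{ik}K_{kj}-D_i\du_j-\du_i\du_j,\\
R_{0ijk}&=e_0\Gamma_{ijk}+K_{il}\Gamma_{ljk}+K_{ij}\du_k-K_{ik}\du_j,\\
R_{ij0k}&=D_iK_{jk}-D_jK_{ik}-2\omega_{ij}\du_k,\\
R_{ijkl}&=\mathsf R_{ijkl}+K_{il}K_{jk}-K_{ik}K_{jl},
\end{split}\label{curv}
\end{equation}
where
\[
\mathsf R_{ijkl}=e_i\Gamma_{jkl}-e_j\Gamma_{ikl}+\Gamma_{jkn}\Gamma_{inl}-\Gamma_{ikn}\Gamma_{jnl}-(\Gamma_{ijn}-\Gamma_{jin})\Gamma_{nkl}.
\]
We put $\mathsf R_{ij}=\mathsf R_{kijk}$.

Every solution of \eqref{EE} satisfies the evolution equations
\begin{subequations}\label{ev}
\begin{align}
&e_0K_{ij}+\theta K_{ij}-D_i\du_j-\du_i\du_j+\mathsf R_{ij}=(\tfrac13\rho+\Lambda)\delta_{ij}-2\eta\sigma_{ij},\label{evK}\\
&e_0\Gamma_{ijk}+K_{il}\Gamma_{ljk}+K_{ij}\du_k-K_{ik}\du_j=D_jK_{ki}-D_kK_{ji}-2\omega_{jk}\du_i,\label{evG}\\
&e_0z_i=e_iw+\du_iw-K_{ij}z_j,\label{evz}\\
&a_1\big[e_0\alpha+(\alpha+\tfrac13\theta)\alpha\big]+\tfrac43\vartheta\alpha+a_2\big[D_iq_i+(z_i+2\du_i)q_i\big]=2|\sigma|^2,\label{eva}\\
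&a_2\big[e_0q_i+(\alpha+2\eta)q_i+K_{ji}q_j\big]+\tfrac43\vartheta q_i+\tfrac13a_1\big[e_i\alpha+(z_i+4\du_i)\alpha\big]\nonumber\\
&\qquad-\tfrac43e_i\theta+2D_j\omega_{ij}+4\omega_{ij}\du_j-2\sigma_{ij}(z_j+\du_j)=0.\label{evq}
\end{align}
\end{subequations}
The first is the $ij$ component of \eqref{EE}. The second is the identity $R_{0ijk}=R_{jk0i}$, and the third is \eqref{comm} applied to $\phi$. The last two are the conservation laws divided by $\eta$. With $Q=a_2\eta q$ and $\pi=-2\eta\sigma$, those laws are
\begin{gather*}
e_0\rho+\tfrac43\theta\rho+D_iQ_i+2\du_iQ_i+\pi_{ij}\sigma_{ij}=0,\\
e_0Q_i+\theta Q_i+K_{ji}Q_j+\tfrac43\rho\du_i+\tfrac13e_i\rho+D_j\pi_{ij}+\pi_{ij}\du_j=0 .
\end{gather*}
In \eqref{evq} we have eliminated $D_j\sigma_{ij}$ with the $0i$ component of \eqref{EE},
\begin{equation}
D_jK_{ij}-e_i\theta+2\omega_{ij}\du_j=-a_2\eta q_i. \label{cod}
\end{equation}

All undifferentiated terms in these equations are homogeneous quadratic polynomials in $(V,\eta,\vartheta,H)$. We write $\simeq$ for equality up to such terms. Thus $\mathsf R_{ij}\simeq e_k\Gamma_{ijk}-e_ib_j$, and we have the constraints
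\begin{equation}
e_jK_{ij}\simeq e_i\theta,\qquad e_ib_i\simeq0,\qquad \mathsf R_{[ij]}\simeq0,\qquad e_{[i}z_{j]}\simeq0. \label{cons}
\end{equation}
They come, in order, from \eqref{cod}, the Hamiltonian constraint for $R_{ijji}$, the symmetry of $R_{kijk}$, and the commutator $[e_i,e_j]\phi$.

\subsection{A causal energy current}

\begin{proposition}\label{p:sym}
There are constant symmetric matrices $B^\mu$ and a homogeneous quadratic map $\mathcal N$ such that every solution of \eqref{EE} satisfies
\begin{equation}
B^\mu e_\mu V=\mathcal N(V,\eta,\vartheta,H). \label{SH}
\end{equation}
Moreover, $B^0+y_iB^i$ is positive definite whenever $|y|<1$.
\end{proposition}

\begin{proof}
We construct quadratic forms $J^\mu(V)$ such that $e_\mu J^\mu$ is a sum of components of $V$ multiplied by the differentiated parts of \eqref{ev} and \eqref{cons}. This will be an algebraic identity, valid with $V$ and $e_\mu V$ as independent variables. Comparing the coefficients of $V$ then gives \eqref{SH}, with $B^\mu$ the Hessian of $J^\mu$. In this proof, $\doteq$ denotes equality up to sums of that form.

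\emph{The fluid.} The trace and the antisymmetric part of \eqref{evK}, simplified with \eqref{cons}, combine with \eqref{evz}--\eqref{evq} to give
\begin{equation}
\begin{gathered}
a_1e_0\alpha\simeq-a_2e_iq_i,\qquad e_0\theta\simeq e_i\du_i,\qquad e_0z_i\simeq e_i\alpha-e_i\theta,\\
a_2e_0q_i\simeq-\tfrac13a_1e_i\alpha+\tfrac43e_i\theta-2e_j\omega_{ij},\qquad e_0\omega_{ij}\simeq e_{[i}\du_{j]}\simeq e_{[i}q_{j]}.
\end{gathered}\label{fl}
\end{equation}
Let $d=a_1-4$ and $c_1=d+a_2$, and define
\begin{align*}
2J_F^0&=\frac{da_1(a_1+a_2)}{a_2}\alpha^2+4d\theta^2+3a_2c_1|q|^2+8a_2\,q\cdot z+\frac43a_1|z|^2+6c_1|\omega|^2,\\
J_F^j&=d(a_1+a_2)\alpha q_j-4d\theta\du_j+(6c_1q_i+8z_i)\omega_{ij}.
\end{align*}
Insert \eqref{fl} in $e_0J_F^0$. The coefficient of $e_i\alpha$ is
\[
-\tfrac13a_1(3c_1q_i+4z_i)+4a_2q_i+\tfrac43a_1z_i=-d(a_1+a_2)q_i,
\]
and the coefficient of $e_i\theta$ is $4d\du_i$. The terms containing $\omega$ are $-(6c_1q_i+8z_i)e_j\omega_{ij}-6c_1\omega_{ij}e_jq_i$. Since $\omega_{ij}e_jz_i\doteq0$, we obtain $e_\mu J_F^\mu\doteq0$. With $\tilde q=q+4z/(3c_1)$, the part of $2J_F^0$ containing $q$ and $z$ equals
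\[
3a_2c_1|\tilde q|^2+\frac{4d(a_1+a_2)}{3c_1}|z|^2.
\]
Hence $J^0_F$ is positive definite in $(\alpha,\theta,q,z,\omega)$.

\emph{The metric.} We adapt the first-order energy for tetrad formulations found in \cite{ERW,FS}. By \eqref{evK}, \eqref{evG}, and $\mathsf R_{ij}\simeq\mathsf R_{ji}$,
\[
e_0\big(\tfrac12|K|^2+\tfrac14|\Gamma|^2\big)\doteq-e_k(K_{ij}\Gamma_{jik})+K_{ij}e_j(b_i+\du_i)+2\omega_{ij}e_i\du_j .
\]
By \eqref{cons} and \eqref{fl}, the last two terms are $\doteq e_j[(K_{ij}-\theta\delta_{ij})(b_i+\du_i)]+\theta e_0\theta+e_0|\omega|^2$. Therefore $e_\mu J_G^\mu\doteq0$, where
\[
2J_G^0=|K|^2+\tfrac12|\Gamma|^2-\theta^2-2|\omega|^2,\qquad J_G^k=K_{ij}\Gamma_{jik}-(K_{ik}-\theta\delta_{ik})(b_i+\du_i).
\]
We take $J=J_G+C_*J_F$ with $C_*$ large. Since $2J_G^0=|\sigma|^2+\frac12|\Gamma|^2-\frac23\theta^2-|\omega|^2$, the form $J^0$ is positive definite.

\emph{Causality.} By convexity and rotation invariance, it remains to show that $J^0-J^3\ge0$. Let $A,B\in\{1,2\}$. The form $J_F^0-J_F^3$ is the sum of a transverse part in $(q_A,z_A,\omega)$ and a longitudinal part in $Y=(\alpha,\theta,q_3,z_3)$. The transverse part is positive definite, because $a_2>1$ and twice this part is
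\[
3a_2c_1|\tilde q_A|^2+\frac{4d(a_1+a_2)}{3c_1}|z_A|^2+6c_1|\omega|^2-12c_1\tilde q_A\omega_{A3}.
\]
For longitudinal fields depending only on $x^0$ and $x^3$, \eqref{fl} takes the form $e_0Y+\mathsf Ae_3Y\simeq0$. The identity for $J_F$ shows that $\mathsf A$ is self-adjoint for the inner product defined by $J_F^0$, and that the longitudinal part is $\langle Y,(1-\mathsf A)Y\rangle$. The characteristic polynomial of $\mathsf A$ is $\Pi(x^2)$, so this part is nonnegative. On its kernel $\mathsf AY=Y$, and the $\theta$ component of this equation is $\theta+\du_3=0$. It follows that
\begin{equation}
\mathcal Q:=|\omega|^2+|\du_A|^2+(\theta+\du_3)^2\le C(J_F^0-J_F^3). \label{Q}
\end{equation}
Now let $S$ be the symmetric part of $K$, and set $\varkappa=K_{AA}$, $G_{AB}=\Gamma_{BA3}$, and $\gamma_A=\Gamma_{BAB}$. Denote by $S^\circ$ and $G^\circ$ the symmetric traceless parts of the $2\times2$ matrices $S_{AB}$ and $G_{AB}$. Using $G_{AA}=-b_3$ and $b_A=\gamma_A+\Gamma_{3A3}$, we find
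\begin{align*}
2(J_G^0-J_G^3)={}&|S^\circ-G^\circ|^2+|\Gamma_{3A3}|^2+\Gamma_{312}^2+\tfrac12(\varkappa-b_3)^2-|\omega|^2\\
&+|G_{[AB]}|^2-2\omega_{AB}G_{[AB]}+\varkappa^2-2\varkappa(\theta+\du_3)\\
&+|S_{A3}|^2+|S_{A3}+\gamma_A|^2+2\omega_{A3}(\gamma_A+\du_A)+2S_{A3}\du_A .
\end{align*}
By Young's inequality this is at least $-C\mathcal Q$. In view of \eqref{Q}, $J^0-J^3\ge0$ for $C_*$ large.
\end{proof}

\subsection{Local existence}

We use the standard theory of quasilinear symmetric hyperbolic systems \cite{Kato,Taylor}. Smooth data on $\Si$ give a unique smooth local solution, which depends continuously on the data on compact time intervals. The solution continues as long as it stays in a compact subset of the state space and has bounded $C^1$ norm. We also use two other results.
\begin{enumerate}
\item[(i)] If such a system and its data are analytic, then a smooth solution on a slab is analytic on the whole slab \cite{AM}.
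\item[(ii)] Gevrey data for \eqref{EE} on $\Si$ with $\ep>0$, and in particular analytic data, have a smooth globally hyperbolic development \cite[Theorem 1]{BDN}.
\end{enumerate}
The next statement is close to the local results of \cite{BDRS,BDN22}. We include its proof because we need it for the system \eqref{SH} and for all frames \eqref{frame}.

\begin{proposition}\label{p:local}
Every smooth initial data set has a maximal globally hyperbolic development, unique up to isometry. The solution at a point to the future of $\Si$ depends only on the data in its causal past.
\end{proposition}

\begin{proof}
On $\Si$, orthonormalize the $X_I$ with respect to $h$ and apply the boost that takes $n$ to $u$. This gives an initial frame $e_i$, and the data then determine $V|_\Si$. Label points by their flow line and by proper time $t$ from $\Si$. Then $e_0=\partial_t$ and $e_i=y_i\partial_t+E_i^IX_I$. By \eqref{comm},
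\[
\partial_tE_i^I=-K_{ij}E_j^I,\qquad \partial_ty_i=\du_i-K_{ij}y_j,\qquad \partial_t\phi=\alpha-\theta .
\]
Together with \eqref{SH}, these equations form a closed system. By Proposition \ref{p:sym} it is symmetric hyperbolic with respect to every spacelike hypersurface. The energy estimate on lens-shaped regions gives local uniqueness and the domain of dependence property.

A solution of this system defines a metric, by declaring the $e_\mu$ orthonormal. Call the solution \emph{geometric} if this metric, $u=e_0$, and $\eta=e^\phi$ solve \eqref{EE}, the frame is Fermi--Walker transported, and $V$ has the meaning given above. This amounts to the vanishing of finitely many analytic functions of the unknowns and their derivatives.

For analytic data, (ii) and uniqueness show that the solution is geometric near $t=0$. By (i) it is then geometric on its whole interval of existence. By Lemma \ref{l:con}, smooth data are limits of analytic data that satisfy the constraints. Continuous dependence shows that the solution is geometric for smooth data as well. The maximal development is obtained from local existence and uniqueness as in \cite{CBG}.
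\end{proof}

\subsection{Temperature as a clock}\label{ss:clock}

Suppose that $w<0$ on $\Si$. Extend $\phi_0=\log\eta_0$ to be constant along the flow lines, and use $\tau=\phi-\phi_0$ as time. It increases toward the past, and $\eta=\eta_0e^\tau$. In this gauge
\[
e_0=w\partial_\tau,\qquad e_i=y_i\partial_\tau+E_i^IX_I,\qquad y_i=z_i-\zeta_i,\qquad \zeta_i=E_i^IX_I\phi_0 ,
\]
and \eqref{comm} gives $e_0E=-KE$ and $e_0\zeta=-K\zeta$. With \eqref{SH} we again have a symmetric hyperbolic system, as long as $w<0$ and $|y|<|w|$. These inequalities also say that the level sets of $\tau$ are spacelike.

A solution of this system that comes from an initial data set is geometric on its whole interval of existence. Indeed, if it is geometric up to some time, then by continuity it induces an initial data set on that slice. The development of those data, written in the same gauge, solves the same system. By uniqueness the solution is geometric slightly beyond that time.

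We now rescale, setting
\[
\iota=1,\ \ s=\tau\quad\text{(past)},\qquad\qquad \iota=0,\ \ s=-\tau\quad\text{(future)}.
\]
A bar denotes division by $\eta^\iota$. Fix $\nu=m^2$. For a parameter $\delta\in(0,1]$, write $\bar E=\delta e^{-\nu s}Z$. A system $C^\mu e_\mu V=\mathcal N$ with constant matrices and a homogeneous quadratic right side becomes
\begin{equation}
(\bar wC^0+\bar y_iC^i)\partial_\tau\bar V+\delta e^{-\nu s}Z_i^IC^iX_I\bar V=\mathcal N(\bar V,\bar\eta,\bar\vartheta,\bar H)-\iota(\bar wC^0+\bar z_iC^i)\bar V . \label{resc}
\end{equation}
The other variables obey
\begin{equation}
\partial_\tau(\bar E,\bar\zeta)=-\Big(\iota+\frac{\bar K}{\bar w}\Big)(\bar E,\bar\zeta),\qquad \partial_\tau\bar\eta=(1-\iota)\bar\eta,\qquad\partial_\tau\bar\vartheta=(\tfrac13-\iota)\bar\vartheta,\qquad\partial_\tau\bar H=-\iota\bar H . \label{aux}
\end{equation}
Let $U=(\bar V,\bar\zeta,Z,\bar\vartheta,\bar H)$ in the past, where $\bar\eta=1$. Let $U=(V,\zeta,Z,\vartheta,\eta)$ in the future, where $H$ is a constant. Let $\mathcal O=\{\bar w<0,\ |\bar y|<c|\bar w|\}$, with $c\in(0,1)$ so small that the coefficient of $\partial_\tau\bar V$ in \eqref{resc} is invertible for both \eqref{SH} and \eqref{ev}. These two systems then take the respective forms
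\begin{align}
\partial_sU+\delta e^{-\nu s}\mathbf B^I(U)X_IU&=G(U),\label{S}\\
\partial_sU+\delta e^{-\nu s}\mathbf C^I(U)X_IU&=F(U),\label{O}
\end{align}
with coefficients that are smooth on $\mathcal O$ and independent of $\delta$. There is a smooth positive definite matrix $\mathbf S(U)$ such that the $\mathbf S\mathbf B^I$ are symmetric. It equals $B^0+\bar y_iB^i/\bar w$ on the $\bar V$ block and the identity elsewhere.

The solution of \eqref{S} that comes from an initial data set is geometric, so it also solves \eqref{O}. We use \eqref{S} for energy estimates and \eqref{O} for pointwise estimates.

\section{Homogeneous solutions and linear stability analysis\label{s:hom}}

This section studies the ODE $\partial_sU=F(U)$. We call a zero $U_*$ of a vector field $F$ on an open subset of $\RR^n$ \emph{normally attracting} if it lies on a $k$-dimensional manifold of zeros and $F'(U_*)$ has $n-k$ eigenvalues with negative real part, counted with multiplicity.

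\subsection{Homogeneous dynamics}

The set where $\Gamma$, $q$, $z$, $\zeta$, and $\omega$ vanish is invariant. On it, with a prime for $e_0$, the ODE describes Bianchi I spacetimes:
\begin{equation}
\begin{gathered}
\theta'=-\theta^2+\rho+3\Lambda,\qquad \sigma'=-(\theta+2\eta)\sigma,\qquad \eta'=(\alpha-\theta)\eta,\\
a_1\alpha'=-a_1(\alpha+\tfrac13\theta)\alpha-\tfrac43\vartheta\alpha+2|\sigma|^2 .
\end{gathered}\label{B1}
\end{equation}
These equations imply $\rho'=-\frac43\theta\rho+2\eta|\sigma|^2$. The quantity $\mathcal H=\frac13\theta^2-\frac12|\sigma|^2-\Lambda-\rho$ obeys $\mathcal H'=-2\theta\mathcal H$. When $\mathcal H=0$,
\begin{equation}
\theta'=-\tfrac23(\theta^2-3\Lambda)-\tfrac12|\sigma|^2 . \label{theta}
\end{equation}

\begin{lemma}\label{l:hom}
Consider a solution of \eqref{B1} with $\mathcal H=0$ and, initially, $\theta>0$, $\eta>0$, and $0\le\rho\le\ep$.

(a) If $\Lambda>0$, then to the future $w<0$, $\eta\to0$, $\alpha\to0$, and $K\to H\,\mathrm{Id}$.

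(b) If $\sigma\ne0$ initially, then to the past $w<0$, $\eta\to\infty$, $\alpha/\eta\to-2$, and $K/\eta\to p(\sigma)/m$.
\end{lemma}

\begin{proof}
Initially $\alpha\le0$, so $w<0$.

(a) The inequality $\rho\ge0$ persists. Hence $\theta\ge3H$, $|\sigma|^2\le\frac23\theta^2$, and $\alpha\ge-\vartheta/a_1$. At a point where $w=0$ we would have $\alpha=\theta$ and
\[
w'=-\tfrac23\theta^2+\Big(\frac12+\frac2{a_1}\Big)|\sigma|^2-\frac{4\vartheta\theta}{3a_1}-2\Lambda<0 .
\]
So $w$ stays negative, and $\eta$ and $\vartheta$ decrease. By \eqref{theta}, $\theta$ does not increase. All variables are therefore bounded, and the solution is global with $\eta>0$. By \eqref{theta} again $\theta\to3H$, and then $\sigma\to0$ because $\mathcal H=0$ and $\rho\ge0$. When $\alpha\ge0$ we have $\alpha'\le-H\alpha+2|\sigma|^2/a_1$, so $\limsup\alpha\le0$. It follows that $\limsup w\le-3H$. Thus $\eta$ and $\vartheta$ tend to zero, and $\alpha\ge-\vartheta/a_1$ gives $\alpha\to0$.

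(b) The direction of $\sigma$ is constant and $\sigma$ never vanishes. Since $\alpha'>0$ when $\alpha=0$, the inequality $\alpha\le0$ persists to the past. By \eqref{theta}, $\theta$ increases to the past. Hence $w<0$. Set $x=\theta/\eta>0$ and $\beta=-\alpha/\eta\ge0$, and define a backward time $r$ by $d/dr=-\eta^{-1}e_0$. With $\iota=1$, \eqref{B1} becomes
\begin{equation}
\begin{gathered}
\frac{dx}{dr}=\beta(a_1-x)-\bar\vartheta-9\bar H^2,\qquad \frac{d\bar\sigma}{dr}=(2-\beta)\bar\sigma,\qquad \frac{d\phi}{dr}=x+\beta,\\
\frac{d\beta}{dr}=-2\beta^2-\frac23x\beta+\frac{4\bar\vartheta\beta+6|\bar\sigma|^2}{3a_1}.
\end{gathered}\label{B2}
\end{equation}
The constraint $\mathcal H=0$ reads $|\bar\sigma|^2=\frac23x^2+2a_1\beta-2\bar\vartheta-6\bar H^2$. It turns the last equation into
\begin{equation}
\frac{d\beta}{dr}=2\beta(2-\beta)+\frac{2x}3\Big(\frac{2x}{a_1}-\beta\Big)+\frac4{3a_1}\big(\bar\vartheta\beta-3\bar\vartheta-9\bar H^2\big). \label{beta}
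\end{equation}
The quantities $\bar\vartheta$ and $\bar H$ do not increase, and $x\le\max(x(0),a_1)$. By \eqref{beta} $\beta$ is bounded, and by the constraint so is $\bar\sigma$. The solution therefore exists for all $r\ge0$.

Let $\mathcal B(r)=\int_0^r\beta$. Since $\bar\sigma$ is bounded, its equation gives $\mathcal B\ge2r-C$. Hence $\eta\to\infty$, and $\bar\vartheta+\bar H^2\le Ce^{-2\mathcal B/3}$. Integrating the equation for $x$, and using that $\mathcal B$ is nondecreasing, we get $|x-a_1|\le C(1+r)e^{-2\mathcal B/3}\to0$. Now \eqref{beta} reads $d\beta/dr=(2\beta+\frac23a_1)(2-\beta)+o(1)$, so $\beta\to2$. The constraint then gives $|\bar\sigma|^2\to\frac23a_1^2+4a_1$. The limits of $x$ and $|\bar\sigma|$ are the trace and the traceless norm of $p(\sigma)/m$.
\end{proof}

\subsection{The big bang}

For a symmetric matrix $p$ satisfying \eqref{kasner}, let $U_p$ be the point with $\bar K=p/m$, $\bar\alpha=-2$, and all other components zero. There $\bar w=-1/m$. By \eqref{B2}, these points form a four-dimensional sphere of zeros of $F$.

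\begin{lemma}\label{l:past}
If $p\in\mathcal P$, then $U_p$ is normally attracting.
\end{lemma}

\begin{proof}
A constant rotation of the frame makes $p$ diagonal. In \eqref{resc}, the term $\bar y_iC^i\partial_\tau\bar V$ is of second order at $U_p$. So the linearization is obtained from \eqref{ev} by replacing $e_iV$ with $z_iV$, and $e_0V$ with $w(\eta\,\partial_s\bar V+V)$. The equations are invariant under $e_i\to-e_i$. Hence the even variables $(\bar K,\bar\alpha,\bar\vartheta,\bar H)$ decouple, at linear order, from the odd ones.

The even variables obey \eqref{B2} together with $d\bar\omega/dr=-\beta\bar\omega$, and $\partial_s=m\,d/dr$ at $U_p$. In the time $r$, the variables $\bar\vartheta$, $\bar H$, $x$, and $\bar\omega$ contribute the eigenvalues $-2/(3m)$, $-1/m$, $-2$, and $-2$. The block for $(|\bar\sigma|^2,\beta)$ is
\[
\begin{pmatrix}0&-\frac43a_1^2-8a_1\\ 2/a_1&-8-\frac23a_1\end{pmatrix},
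\]
with eigenvalues $-4$ and $-4-\frac23a_1$. The four remaining directions change $\sigma/|\sigma|$ and are tangent to the sphere.

For the odd variables we drop the bars, do not sum over indices, and set $\psi_i=z_i+\du_i=q_i+\frac23z_i$. Equations \eqref{evz}, \eqref{evq}, and \eqref{evG} give
\begin{align*}
\partial_sz_i&=\du_i+p_iz_i,\\
\partial_sq_i&=-(1-p_i)q_i-\frac2{a_2}(1-2m+p_i)\psi_i,\\
\partial_s\Gamma_{ijk}&=-(1-p_i)\Gamma_{ijk}+(p_i-p_k)\Gamma_{jki}-(p_i-p_j)\Gamma_{kji}+p_i(\delta_{ij}\psi_k-\delta_{ik}\psi_j).
\end{align*}
Taking combinations, we obtain $\partial_s\psi_i=-\mu_i\psi_i$ and, for distinct $i,j,k$,
\begin{align*}
\partial_s\Gamma_{jji}&=-(1-p_i)\Gamma_{jji}+p_j\psi_i,\\
\partial_s(\Gamma_{ijk}-\Gamma_{jik})&=-2(m+p_k)(\Gamma_{ijk}-\Gamma_{jik}).
\end{align*}
By \eqref{aux}, $\zeta_i$ and $Z_i^I$ have the eigenvalues $-(1-p_i)$ and $-(1-\nu-p_i)$. The odd block is triangular in these variables. Since $p_i\le\sqrt{1-4m^2}<1-2m^2$, all of its eigenvalues are negative by \eqref{stab}.
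\end{proof}

\subsection{The de Sitter limit}

Let $H>0$. For small $z\in\RR^3$, define a point $U^z$ by
\[
K=\sqrt{H^2+|z|^2/9}\ \mathrm{Id},\qquad \du=-z/3,\qquad\Gamma_{ijk}=\du_j\delta_{ik}-\du_k\delta_{ij},
\]
with $\alpha$, $q$, $\zeta$, $Z$, $\vartheta$, and $\eta$ equal to zero.

These constant values of $V$ occur in de Sitter space. Take $g=\Omega^2g_{\rm Mink}$ with $\Omega^{-1}=-f_\mu x^\mu$, where $f$ is a constant covector with $f_0>0$ and $f_0^2-f_if_i=H^2$. Take $e_\mu=\Omega^{-1}\partial_\mu$ and $\phi=-3\log\Omega$. Then $\nabla_\mu e_\nu=f_\nu e_\mu-g_{\mu\nu}f^\beta e_\beta$, which gives the values above with $z_i=-3f_i$. Here $R_{\mu\nu}=\Lambda g_{\mu\nu}$ and $\alpha=q=\sigma=\omega=0$, so \eqref{ev} holds with $\eta=\vartheta=0$. The points $U^z$ therefore form a three-dimensional manifold of zeros of $F$.

\begin{lemma}\label{l:future}
The point $U^0$ is normally attracting.
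\end{lemma}

\begin{proof}
At $U^0$ we have $e_0=3H\partial_s$, and the terms $e_iV$ do not contribute at linear order. Writing $K$ for the perturbation of $K$, the linearized equations are
\begin{gather*}
3\partial_sK=-3K-(\tr K)\,\mathrm{Id},\qquad 3\partial_s\alpha=-\alpha,\qquad 3\partial_sq=-q,\qquad \partial_sz=-q,\\
3\partial_s\Gamma_{ijk}=-\Gamma_{ijk}-\delta_{ij}\du_k+\delta_{ik}\du_j .
\end{gather*}
The variables $\zeta$, $Z$, $\vartheta$, and $\eta$ have the eigenvalues $-\frac13$, $\nu-\frac13$, $-\frac13$, and $-1$. The system is triangular. All eigenvalues are negative except for the three zeros that belong to $z$.
\end{proof}

Along the solutions of Lemma \ref{l:hom}, $Z$ obeys a linear equation whose matrix converges to one with negative spectrum, so $Z\to0$. Thus data satisfying \eqref{hyp}, with any initial $Z$, give orbits of $F$ in $\mathcal O$ that converge to normally attracting zeros. The limit is $U_{p(\sigma_0)}$ in the past and $U^0$ in the future.

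\section{Nonlinear stability\label{s:nonlinear}}

\subsection{From the ODE to the full equations}

In this subsection \eqref{S} and \eqref{O} are arbitrary systems with the properties listed in section \ref{ss:clock}. Let $\mathcal K_0\subset\mathcal O$ be a compact set such that every orbit of $F$ starting in $\mathcal K_0$ converges to a normally attracting zero in $\mathcal O$. Let $\mathcal W$ be any neighborhood of the set of these limits.

\begin{lemma}\label{l:ode}
There are compact sets $\mathcal K_1,\mathcal K_2\subset\mathcal O$, with $\mathcal K_1$ a neighborhood of $\mathcal K_0$, and constants $\delta_1,\gamma>0$ and $C_1\ge1$ with the following property. Suppose that $U(0)\in\mathcal K_1$ and
\[
\partial_sU=F(U)+f(s),\qquad |f(s)|\le\delta_1e^{-\nu s/2}.
\]
Then $U(s)\in\mathcal K_2$ for all $s\ge0$, and $|U(s)-U_\infty|\le C_1e^{-\gamma s}$. The limit $U_\infty$ lies in $\mathcal W$, on the manifold of zeros through one of the limits of $\mathcal K_0$. The forward propagator of $\partial_sY=F'(U(s))Y$ has norm at most $C_1$.
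\end{lemma}

\begin{proof}
Let $U_*$ be the limit of a point of $\mathcal K_0$. Choose coordinates $(U_\parallel,U_\perp)$ centered at $U_*$ in which the manifold of zeros is $\{U_\perp=0\}$. At each of these zeros, $F'$ annihilates the $\parallel$ directions. At $U_*$, its $\perp\perp$ block therefore has spectrum in the open left half-plane. For a suitable Euclidean norm and some $\gamma\in(0,\nu/2)$, we thus have on a small ball inside $\mathcal W$
\[
\partial_s|U_\perp|\le-\gamma|U_\perp|+C|f|,\qquad |\partial_sU_\parallel|\le C|U_\perp|+C|f| .
\]
If $\delta_1$ is small, a solution that enters a much smaller ball stays in the first ball and converges at rate $\gamma$. The unperturbed orbit enters the smaller ball at a finite time. By continuity, so do the solutions with nearby data and small $f$. Covering $\mathcal K_0$ by finitely many such neighborhoods proves the claims about $U$.

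By the block structure, $e^{sF'(U_\infty)}$ is bounded for $s\ge0$, uniformly in $U_\infty$. Since $F'(U(s))-F'(U_\infty)=O(e^{-\gamma s})$ is integrable, Gronwall's inequality bounds the propagator.
\end{proof}

Define $\|U\|_N^2=\sum\|\mathcal XU\|_{L^2(\Si)}^2$, where $\mathcal X$ ranges over all products of at most $N$ of the $X_I$.

\begin{proposition}\label{p:global}
There is an $N$ such that for every $R$ there is a $\delta_0>0$ with the following property. Let $\delta\le\delta_0$, and let $U$ be the maximal smooth solution of \eqref{S} with data $U_0:\Si\to\mathcal K_1$ satisfying $\|U_0\|_N\le R$. Suppose that $U$ also solves \eqref{O}. Then $U$ exists for all $s\ge0$, its spatial derivatives $X_IU$ are bounded, and the conclusions of Lemma \ref{l:ode} hold at every point of $\Si$. In particular, $\partial_sU=O(e^{-\gamma s})$.
\end{proposition}

\begin{proof}
Let $\mathcal K_3\subset\mathcal O$ be a compact neighborhood of $\mathcal K_2$. For $N\ge4$, Sobolev embedding gives $|X_IU_0|\le C_SR$ with a fixed constant $C_S$. Set $R_1=2C_1(C_SR+1)$. We make the bootstrap assumptions
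\begin{equation}
U\in\mathcal K_3,\qquad |X_IU|\le R_1\qquad\text{on }[0,s_*)\times\Si . \label{boot}
\end{equation}
Below, $C_0$ depends only on $\mathcal K_3$ and the system. The constants $C$ may also depend on $N$ and $R$, but not on $\delta$ or $s_*$.

Let $\mathcal E=1+\sum\int_\Si\langle\mathbf S(U)\mathcal XU,\mathcal XU\rangle$. It is equivalent to $1+\|U\|_N^2$, with constants independent of $N$. Apply $\mathcal X$ to \eqref{S}. By \eqref{boot} and the Moser commutator estimate \cite{Taylor},
\begin{align*}
\|[\mathcal X,\mathbf B^I(U)X_I]U\|_{L^2}&\le C(1+\|U\|_N),\\
\|\mathcal XG(U)-G'(U)\mathcal XU\|_{L^2}&\le C(1+\|U\|_{N-1}).
\end{align*}
For the second bound, write $\mathcal X=\mathcal X'X_I$; the left side is then the norm of $[\mathcal X',G'(U)]X_IU$. When $\mathcal X$ is the identity, the bound follows from \eqref{boot}. Also, $|\partial_s\mathbf S(U)|\le C_0+C\delta$ by \eqref{S}. Integrating the symmetric term by parts, we get
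\[
\frac{d\mathcal E}{ds}\le(C_0+C\delta)\mathcal E+C(1+\|U\|_{N-1})\mathcal E^{1/2}.
\]
Since $U$ is bounded, $\|U\|_{N-1}\le\varepsilon\|U\|_N+C_\varepsilon$ for every $\varepsilon>0$. If $C\delta\le1$, we conclude that $d\mathcal E/ds\le(C_0+2)\mathcal E+C$. Hence
\[
\|U(s)\|_N\le Ce^{(C_0+2)s/2}.
\]

The exponent does not depend on $N$. Fix $N\ge\max(4,4(C_0+2)/\nu)$. By Sobolev embedding and interpolation,
\[
\|U\|_{C^2}\le C\|U\|_4\le C\|U\|_0^{1-4/N}\|U\|_N^{4/N}\le Ce^{\nu s/2}.
\]
Therefore $f=-\delta e^{-\nu s}\mathbf C^I(U)X_IU$ satisfies $|f|+|X_If|\le C\delta e^{-\nu s/2}$.

For small $\delta$, Lemma \ref{l:ode} applies to \eqref{O} at each point of $\Si$, with $f$ extended by zero beyond $s_*$. It gives $U\in\mathcal K_2$. Differentiating \eqref{O}, we have $\partial_sX_IU=F'(U)X_IU+X_If$. The bound on the propagator then gives
\[
|X_IU|\le C_1(C_SR+2C\delta/\nu)\le R_1/2
\]
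for small $\delta$. Both assumptions in \eqref{boot} are improved. By the continuation criterion, the solution is global and the estimates hold for all $s\ge0$.
\end{proof}

\subsection{Proof of the theorems}

\noindent\emph{Proof of Theorem \ref{t:main}.} For the data $(L^2h,L^2\kappa,\eta_0,0)$, the initial frame is $L^{-1}$ times an $h$-orthonormal frame. So $K$ does not depend on $L$, while $\Gamma$ and $z=\zeta$ are $O(L^{-1})$. By \eqref{con},
\[
q=O(L^{-1}),\qquad \rho=\tfrac13\theta_0^2-\tfrac12|\sigma_0|^2-\Lambda+O(L^{-2}).
\]
These bounds hold with any number of $X_I$ derivatives. Take $\delta=1/L$, so that $Z(0)$ does not depend on $L$.

In each time direction, the initial value of $U$ thus converges in $C^\infty$, as $L\to\infty$, to a map $U_0^\infty$. Its values are homogeneous data as in Lemma \ref{l:hom}. By section \ref{s:hom}, we may take $\mathcal K_0=U_0^\infty(\Si)$. In the past we choose $\mathcal W$ so that $U_p\in\mathcal W$ implies $p\in\mathcal P$. In the future we choose it so that $U^z\in\mathcal W$ implies $|z|\le3H/4$. Let $R=\|U_0^\infty\|_N+1$.

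For $L$ large we have $\delta\le\delta_0$, the initial value of $U$ lies in the interior of $\mathcal K_1$, and its norm is less than $R$. The last two conditions are open, so they also hold for nearby data. Proposition \ref{p:global} now gives a geometric solution for all $\tau\in\RR$, with $\eta=\eta_0e^\tau>0$. The function $\tau$ has a timelike gradient and compact level sets. Hence it takes all real values along every inextendible causal curve, and its level sets are Cauchy surfaces.

Let $P=P^0e_0+P^ie_i$ be the future-directed tangent of a causal geodesic, and let $\vec P=(P^i)$. Along the geodesic,
\[
P(\tau)=-(|w|P^0-y\cdot\vec P),\qquad P(P^0)=-K_{ij}P^iP^j-P^0\du\cdot\vec P .
\]
Therefore
\begin{equation}
\frac{d\log P^0}{d\tau}=\frac{K_{ij}P^iP^j+P^0\du\cdot\vec P}{P^0(|w|P^0-y\cdot\vec P)} . \label{geo}
\end{equation}

\emph{Proof of (C).} We have $U=U_{p_\infty(x)}+O(e^{-\gamma\tau})$ as $\tau\to\infty$. The map $p_\infty$ is continuous because the convergence is uniform. In particular $|w|=\eta\,(1/m+O(e^{-\gamma\tau}))$, so the proper time to the past end of a flow line is
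\[
t=\int_\tau^\infty\frac{d\tau'}{|w|}=\frac{m+O(e^{-\gamma\tau})}{\eta}.
\]
This gives the first two limits in \eqref{asym}. The third follows from $\rho/\eta^2=\bar\vartheta+a_1\bar\alpha\to-2a_1$ and $a_1m=1-2m$. The fourth follows from
\[
R_{\mu\nu}R^{\mu\nu}=\tfrac43\rho^2+4\eta^2|\sigma|^2-2a_2^2\eta^2|q|^2+4\Lambda^2 .
\]
In \eqref{geo}, $y/w$ and $\du/w$ tend to zero, and $K/|w|\to p_\infty>-m$. The right side is thus at least $-1/2$ for large $\tau$. It follows that $P^0\ge ce^{-\tau/2}$ and $|P(\tau)|\ge ce^{\tau/2}$ for some $c>0$. The affine length to the past is therefore finite.

\emph{Proof of (B).} We have $U=U^{z_\infty(x)}+O(e^{-\gamma s})$ as $s\to\infty$. Since $|w|$ is bounded above and below, $s$ is comparable to proper time. Also $e_\mu V=O(e^{-\gamma s})$, because $\partial_sV$ and $E$ decay and $X_IV$ is bounded. By \eqref{curv}, the curvature converges exponentially to its value at $U^{z_\infty}$, which is that of de Sitter space. Clearly $\ep=c_0\eta_0^{4/3}e^{-4s/3}\to0$.

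In the limit, $K\ge H\,\mathrm{Id}$ and $|\du|\le H/4$. So for large $s$ the right side of \eqref{geo} is positive whenever $|\vec P|\ge P^0/2$. That condition always holds for null geodesics, and it holds for unit timelike geodesics when $P^0\ge2$. Since $s=-\tau$, we conclude that $P^0$ is bounded to the future. Then $P(s)$ is bounded while $s\to\infty$, so the geodesic is future complete.

\emph{Proof of (A).} If the spacetime had a proper $C^2$ extension, some timelike geodesic would leave it in finite proper time (see, e.g., \cite{RingBook}). By (B) this cannot happen to the future. By (C) it cannot happen to the past, since $R_{\mu\nu}R^{\mu\nu}$ would be unbounded near the exit point. The development that we have constructed is therefore inextendible, and it is the maximal one. \hfill$\qed$

\medskip
\noindent\emph{Proof of Theorem \ref{t:torus}.} Take the $X_I$ translation invariant. By Lemma \ref{l:hom}, the homogeneous solution exists for all $\tau$. In each time direction $\bar E\to0$, and the other variables converge to those of a normally attracting zero $U_*$. Apply Proposition \ref{p:global} with $\mathcal K_0=\{U_*\}$, $R=\|U_*\|_N+1$, and $\mathcal W$ as above, to obtain $\delta_0$.

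Restart the evolution at a time $s_1$, writing $\bar E=\delta_0e^{-\nu(s-s_1)}Z$. For $s_1$ large, the homogeneous solution at $s_1$ lies in the interior of $\mathcal K_1$ and has norm less than $R$. By continuous dependence on $[0,s_1]$, the same is true for all nearby data. The proposition applies from $s_1$ on, and (A), (B), and (C) follow as before. \hfill$\qed$

\section{Applications\label{s:appl}}

In this section we assume \eqref{window}.

\subsection{The Friedmann singularity is unstable}

The flat radiation-filled Friedmann universe solves \eqref{B1} with $\sigma=\alpha=0$, and all of its viscous terms vanish. Add to its data an arbitrarily small shear proportional to $\mathrm{diag}(2,-1,-1)$, with a positive coefficient, and adjust $\theta_0$ so that $\rho=\ep$. Theorem \ref{t:torus} applies. The Friedmann data therefore lie in the closure of an open set of data whose big bang is anisotropic and obeys \eqref{asym}. The temperature then grows like $t^{-1/3}$, rather than $t^{-1/2}$.

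\subsection{Mixmaster oscillations}

Take $\Si=S^3$ with left-invariant data in Theorem \ref{t:main}. This gives Bianchi IX solutions whose expansion-normalized shear converges at the singularity, and this behavior persists under perturbations without symmetry. For a perfect radiation fluid, generic non-tilted Bianchi IX solutions oscillate forever \cite{RingIX}.

\subsection{Energy conditions and positivity of $\ep$}

For the solutions constructed here, we can answer the two questions from \cite{BDN} recalled in the introduction. The equilibrium energy density $\ep$ stays positive throughout the maximal development. The measured energy density $T(u,u)$ tends to $-\infty$ at the big bang, even when it is initially close to $\ep$. Thus the weak energy condition fails to the past for an open set of data.

\section{Limitations, open questions, and discussions\label{s:disc}}

\subsection{Choice of frames}

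The description of the past does not cover all causal frames. For $a_2\ge6$ the set $\mathcal P$ is empty. Indeed, $\mu_i>0$ would then force $p_i<1-m$. The numbers $x_i=p_i+m$ would lie in $(0,1)$ and have sum $1+m$, so that $\sum x_i^2\le1+m^2$. But \eqref{kasner} gives $\sum x_i^2=1+2m-5m^2$, which is larger. This excludes the frame $(25/2,25/3)$ obtained from kinetic theory in \cite{BDN}. We do not know the generic past behavior for such frames, or for shear that is not admissible. The endpoint $a_1=4$ is also excluded, because $J_F^0$ degenerates there.

\subsection{Regime of validity}

The ratio of the expansion to the temperature grows like $t^{-2/3}$. The big bang thus lies outside the regime in which a gradient expansion approximates a microscopic theory, and it is consistent with this that the exponents \eqref{kasner} depend on the frame parameter $a_1$. Statement (C) is a theorem about the equations of \cite{BDN}. It does not predict the behavior of a real gas at such scales.

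\subsection{Other extensions}

We have not treated the future when $\Lambda=0$, nor fluids that are not conformal. Proposition \ref{p:global} does not depend on the matter model. Extending the theorems to other BDNK fluids would require analogues of Proposition \ref{p:sym} and of the ODE analysis in section \ref{s:hom}.

\section{Conclusions\label{s:concl}}

For the frames \eqref{window} and $\Lambda>0$, the local existence theorem of \cite{BDN} extends to a complete description of the maximal development, for an open set of data on every closed orientable three-manifold. The spacetimes start at a curvature singularity, end in de Sitter expansion, and admit no $C^2$ extension. The singularity is quiescent and stable because the viscous stress changes the Kasner relations. The proof rests on a symmetric hyperbolic form of the coupled equations with a causal energy current, and on a reduction of the global dynamics to two attractors of an ODE.

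\begin{thebibliography}{99}
\bibitem{BDN} F.~S. Bemfica, M.~M. Disconzi, and J. Noronha, Phys. Rev. D \textbf{98}, 104064 (2018), arXiv:1708.06255.
\bibitem{Kovtun} P. Kovtun, JHEP \textbf{10}, 034 (2019), arXiv:1907.08191.
\bibitem{BDN22} F.~S. Bemfica, M.~M. Disconzi, and J. Noronha, Phys. Rev. X \textbf{12}, 021044 (2022), arXiv:2009.11388.
\bibitem{BDRS} F.~S. Bemfica, M.~M. Disconzi, C. Rodriguez, and Y. Shao, arXiv:1911.02504.
\bibitem{SA} F. Schianchi and F. Abalos, arXiv:2602.20254.
\bibitem{Patel} T. Patel, H.~V. Hirvonen, F.~S. Bemfica, M.~M. Disconzi, J. Noronha, and J.-F. Paquet, arXiv:2611.09582.
\bibitem{Sorensen} M. S{\o}rensen, D. Cors, D. Hilditch, and B. Br\"ugmann, arXiv:2612.37622.
\bibitem{Sro} M. Sroczinski, arXiv:2301.01685.
\bibitem{SZ} M. Sroczinski and K. Zumbrun, arXiv:2510.09287.
\bibitem{BDNS} F.~S. Bemfica, M.~M. Disconzi, J. Noronha, and R.~J. Scherrer, arXiv:2210.13372.
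\bibitem{Friedrich86} H. Friedrich, Commun. Math. Phys. \textbf{107}, 587 (1986).
\bibitem{LVK} C. L\"ubbe and J.~A. Valiente Kroon, Ann. Phys. \textbf{328}, 1 (2013).
\bibitem{BKL} V.~A. Belinskii, I.~M. Khalatnikov, and E.~M. Lifshitz, Adv. Phys. \textbf{19}, 525 (1970).
\bibitem{RingIX} H. Ringstr\"om, Ann. Henri Poincar\'e \textbf{2}, 405 (2001).
\bibitem{RS} I. Rodnianski and J. Speck, Selecta Math. \textbf{24}, 4293 (2018).
\bibitem{FRS} G. Fournodavlos, I. Rodnianski, and J. Speck, J. Amer. Math. Soc. \textbf{36}, 827 (2023).
\bibitem{OPR} H. Oude Groeniger, O. Petersen, and H. Ringstr\"om, arXiv:2309.11370.
\bibitem{BO} F. Beyer and T.~A. Oliynyk, Arch. Ration. Mech. Anal. \textbf{248}, 3 (2024).
\bibitem{FG} A. Franco-Grisales, arXiv:2604.02104.
\bibitem{FU} D. Fajman and L. Urban, arXiv:2211.08052.
\bibitem{BK} V.~A. Belinskii and I.~M. Khalatnikov, Sov. Phys. JETP \textbf{42}, 205 (1975).
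\bibitem{BP} I. Brevik and S.~V. Pettersen, Phys. Rev. D \textbf{61}, 127305 (2000), arXiv:gr-qc/0003039.
\bibitem{Belinski} V.~A. Belinski, Phys. Rev. D \textbf{88}, 103521 (2013).
\bibitem{Grauert} H. Grauert, Ann. of Math. \textbf{68}, 460 (1958).
\bibitem{PMP} A. Pandya, E.~R. Most, and F. Pretorius, Phys. Rev. D \textbf{105}, 123001 (2022).
\bibitem{PP} A. Pandya and F. Pretorius, Phys. Rev. D \textbf{104}, 023015 (2021).
\bibitem{Uggla} C. Uggla, H. van Elst, J. Wainwright, and G.~F.~R. Ellis, Phys. Rev. D \textbf{68}, 103502 (2003).
\bibitem{Friedrich98} H. Friedrich, Phys. Rev. D \textbf{57}, 2317 (1998).
\bibitem{ERW} F.~B. Estabrook, R.~S. Robinson, and H.~D. Wahlquist, Class. Quantum Grav. \textbf{14}, 1237 (1997).
\bibitem{FS} G. Fournodavlos and J. Smulevici, Commun. Math. Phys. \textbf{385}, 1615 (2021).
\bibitem{Kato} T. Kato, Arch. Ration. Mech. Anal. \textbf{58}, 181 (1975).
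\bibitem{Taylor} M.~E. Taylor, \emph{Partial Differential Equations III} (Springer, New York, 1997), Chapters 13 and 16.
\bibitem{AM} S. Alinhac and G. M\'etivier, Invent. Math. \textbf{75}, 189 (1984).
\bibitem{CBG} Y. Choquet-Bruhat and R. Geroch, Commun. Math. Phys. \textbf{14}, 329 (1969).
\bibitem{RingBook} H. Ringstr\"om, \emph{The Cauchy Problem in General Relativity} (European Mathematical Society, Z\"urich, 2009).
\end{thebibliography}

\end{document}
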